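\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cCb}{\overline{\mathcal C}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\db}{\overline{\partial}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}


\begin{document}

\title{Sharp stability and exact reconstruction in the inverse conductivity problem for complex-valued conductivities in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We find the exact asymptotics of the modulus of continuity of the inverse conductivity problem in a simply connected planar domain, for real and for complex conductivities. On a ball of radius $M$ in $H^s$, $s>1$, an error $\varepsilon$ in the Dirichlet-to-Neumann map leaves an $L^2$-uncertainty $(2M+o(1))(\pi r/(4|\ln\varepsilon|))^s$ in a subdomain, where $r$ is the supremum of the conformal radius over that subdomain. The same law holds for Schr\"odinger potentials with any $s>0$. We also reconstruct every complex $W^{1,p}$ conductivity, $p>2$, that equals one on the boundary, by a $\db$-method that has no exceptional points.
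\end{abstract}

\textbf{Key words:} inverse conductivity problem, complex conductivity, optimal stability, resolution, Bukhgeim's solutions, $\db$-method.

\section{Introduction}

Let $\cO\subset\R^2$ be a bounded simply connected Lipschitz domain. In impedance tomography (see \cite{borcea}) one applies voltages on $\partial\cO$, records the resulting currents, and looks for the coefficient $\gamma$ in the equation
\begin{equation}\label{cond}
\operatorname{div}(\gamma\nabla u)=0\quad\text{in }\cO .
\end{equation}
The measurements are encoded in the Dirichlet-to-Neumann (DtN) map $\Lambda_\gamma$. For a direct current $\gamma$ is positive, and for an alternating current it is complex-valued with a positive real part. One wants to know whether the data determine $\gamma$, how $\gamma$ can be computed, and how much of it can still be seen when the data contain an error. This paper is about the last two questions.

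For real $\gamma$, uniqueness and reconstruction are due to Nachman \cite{nachman}. The smoothness assumption was relaxed in \cite{bu}, \cite{kt}, \cite{nrt}, and Astala and P\"aiv\"arinta \cite{ap} treated bounded measurable conductivities. These works use the $\db$-method, which depends on the absence of exceptional points. For complex $\gamma$ the method was justified by Francini \cite{fr} when $\im\gamma$ is small, and a modification of it reconstructs generic conductivities \cite{lv}. Bukhgeim \cite{bukh} introduced solutions with a quadratic phase and proved uniqueness for the Schr\"odinger equation
\begin{equation}\label{schr}
\Delta u=Vu\quad\text{in }\cO
\end{equation}
with a complex potential. This is now known for $V\in L^p$, $p>1$, see \cite{cw}, \cite{feiz}. Lakshtanov, Tejero and Vainberg \cite{ltv} carried Bukhgeim's idea over to the Dirac equation and obtained uniqueness for all complex Lipschitz conductivities. Their paper is our starting point.

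Since the work of Alessandrini \cite{a88}, stability has been stated in the following form: an error $\varepsilon$ in the data causes an error of at most $C|\ln\varepsilon|^{-\alpha}$ in the coefficient. For real planar conductivities such estimates are proved in \cite{bfr}, \cite{cfr}, \cite{sant}. In \cite{sant} the exponent $\alpha$ grows linearly with the smoothness, as it does in three dimensions \cite{nov}. For general planar potentials the known exponents are less than one \cite{ns}, \cite{biy}, and we know of no estimate for complex Lipschitz conductivities. In the other direction, Mandache \cite{man} showed that for planar $C^m$ potentials $\alpha$ cannot exceed $3m/2$ in the real case and $m$ in the complex case; see also \cite{krs}. The loss of resolution with depth has been studied for the linearized problem and for inclusions \cite{nuw}, \cite{as}, \cite{gh}. The role of hyperbolic geometry in the linearized problem was pointed out in \cite{bct}.

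We determine the leading term of the error in the full nonlinear problem, including its constant and its dependence on the position. Let $r(z)$ be the conformal radius of $\cO$ at $z$, that is, $r(z)=1/|\chi'(z)|$, where $\chi$ maps $\cO$ conformally onto the unit disk and $\chi(z)=0$. It lies between $\operatorname{dist}(z,\partial\cO)$ and $4\operatorname{dist}(z,\partial\cO)$, and it equals $1-|z|^2$ for the unit disk. We put $r=0$ on $\partial\cO$ and $r_U=\sup_Ur$. The norm in $H^s(\R^2)$ is $\|(1-\Delta)^{s/2}f\|_{L^2}$, and the norm in $H^s(\cO)$ is the infimum of the norms of the extensions. Our main theorem is as follows.

\begin{theorem}\label{main}
Let $s>1$, $M>0$, $0<c<1$. Let $\mathcal A$ be either the set of all complex-valued or the set of all real-valued $\gamma$ with $\|\gamma-1\|_{H^s(\cO)}\le M$ and $\re\gamma\ge c$. Then, for every non-empty open set $U\subset\cO$,
\begin{equation}\label{law}
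\sup_{\substack{\gamma_1,\gamma_2\in\mathcal A\\ \|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|\le\varepsilon}}\|\gamma_1-\gamma_2\|_{L^2(U)}
=(2M+o(1))\left(\frac{\pi\,r_U}{4\,|\ln\varepsilon|}\right)^{s},\qquad\varepsilon\to0 .
\end{equation}
The same formula holds for equation \eqref{schr} with any $s>0$, if $\mathcal A$ is the set of complex-valued, or real-valued, potentials with $\|V\|_{H^s(\cO)}\le M$ for which the Dirichlet problem is uniquely solvable.
\end{theorem}

Informally, data with error $\varepsilon$ show at the point $z$ the spatial frequencies below $4|\ln\varepsilon|/(\pi r(z))$, and no others. The upper bound in \eqref{law} follows from an inequality that also covers Lipschitz conductivities.

\begin{theorem}\label{ineq}
Let $p>2$, let $K,s,\delta>0$, and let $U\subset\cO$ be open and non-empty. There is $N_0$ such that
\begin{equation}\label{interp}
\|\gamma_1-\gamma_2\|_{L^2(U)}\le(1+\delta)\left(\frac{\pi r_U}{4N}\right)^{s}\|\gamma_1-\gamma_2\|_{H^s(\cO)}+e^{N}\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|
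\end{equation}
for all $N\ge N_0$ and all complex $\gamma_j$ with $\|\gamma_j\|_{W^{1,p}(\cO)}\le K$, $\re\gamma_j\ge1/K$. The same is true for potentials with $\|V_j\|_{L^p(\cO)}\le K$ for which the Dirichlet problem is uniquely solvable.
\end{theorem}

With $s=1$ this gives the modulus $C/|\ln\varepsilon|$ on bounded sets of the uniformly elliptic Lipschitz conductivities considered in \cite{ltv}. The examples of section \ref{invis} show that this order is optimal. The number $N_0$ comes from a compactness argument and is not explicit.

The same solutions give a direct reconstruction method without assumptions of smallness or genericity.

\begin{theorem}\label{rec}
Let $\gamma\in W^{1,p}(\cO)$, $p>2$, be complex-valued, with $\re\gamma>0$ in $\overline\cO$ and $\gamma=1$ on $\partial\cO$. There is $\lambda_0$ such that, for any fixed $\lambda\ge\lambda_0$, the conductivity is recovered exactly from $\Lambda_\gamma$ by solving the linear problems \eqref{ext} and \eqref{dbark} and applying formula \eqref{final}. Neither problem has exceptional points. The number $\lambda_0$ can be chosen uniformly on compact sets of such conductivities.
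\end{theorem}

The DtN map is defined by the bilinear form
\[
\langle\Lambda_\gamma u|_{\partial\cO},v|_{\partial\cO}\rangle=\int_\cO\gamma\nabla u\cdot\nabla v\,d\sigma,\qquad v\in H^1(\cO),
\]
where $u\in H^1(\cO)$ solves \eqref{cond} and $d\sigma$ is the area element. For \eqref{schr} the integrand is $\nabla u\cdot\nabla v+Vuv$. The norm of a DtN map is its operator norm from $H^{1/2}(\partial\cO)$ to $H^{-1/2}(\partial\cO)$.

Section \ref{outline} explains the method and states the intermediate results. Section \ref{proofs} contains the proofs.

\section{Main steps}\label{outline}

\subsection{Reduction to the Dirac equation}

We identify $\R^2$ with $\C$. As observed in \cite{bu}, if $u$ solves \eqref{cond}, then $\phi=\gamma^{1/2}(\partial u,\db u)^t$ solves
\begin{equation}\label{dirac}
\db\phi_1=q_{12}\phi_2,\qquad\partial\phi_2=q_{21}\phi_1,
\end{equation}
where $q_{12}=-\frac12\partial\ln\gamma$ and $q_{21}=-\frac12\db\ln\gamma$. Conversely, a solution $\phi\in W^{1,p}$ of \eqref{dirac} satisfies
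\[
\db(\gamma^{-1/2}\phi_1)=\partial(\gamma^{-1/2}\phi_2),\qquad\db(\gamma^{1/2}\phi_1)+\partial(\gamma^{1/2}\phi_2)=0 .
\]
In a simply connected domain it therefore comes from a solution $u$ of \eqref{cond}, which is unique up to an additive constant.

Let $u_1,u_2$ solve \eqref{cond} with conductivities $\gamma_1,\gamma_2$, and let $\phi,\phi'$ be the corresponding vectors. Alessandrini's identity \cite{a88} reads
\begin{equation}\label{ales}
\langle(\Lambda_{\gamma_1}-\Lambda_{\gamma_2})u_1,u_2\rangle=2\int_\cO F\,(\phi_1\phi_2'+\phi_2\phi_1')\,d\sigma,\qquad F=\frac{\gamma_1-\gamma_2}{\gamma_1^{1/2}\gamma_2^{1/2}} .
\end{equation}

Equation \eqref{schr} fits the same scheme. For $V=V_1$ it is equivalent to \eqref{dirac} for $\phi=(u_1,\db u_1)^t$, with $q_{12}=1$, $q_{21}=V_1/4$. For $V=V_2$ we use $\phi'=(\partial u_2,u_2)^t$ instead, with $q'_{12}=V_2/4$, $q'_{21}=1$. Then
\begin{equation}\label{ales2}
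\langle(\Lambda_{V_1}-\Lambda_{V_2})u_1,u_2\rangle=\int_\cO F\phi_1\phi_2'\,d\sigma,\qquad F=V_1-V_2 .
\end{equation}
In both cases $F$ and the potentials $q=(q_{12},q_{21})$, $q'=(q'_{12},q'_{21})$ are extended by zero outside $\cO$. We assume, as we may, that $2<p<\infty$.

\subsection{Solving the Dirac equation for large $|\lambda|$}

We write
\[
\cC f(z)=\frac1\pi\int\frac{f(z')\,d\sigma_{z'}}{z-z'},\qquad
\cCb f(z)=\frac1\pi\int\frac{f(z')\,d\sigma_{z'}}{\overline z-\overline{z'}},\qquad
\widehat f(k)=\int e_kf\,d\sigma,
\]
where $e_k(z)=e^{i\re(kz)}$. By a {\it phase} we mean a function $P$ that is holomorphic in a neighborhood of $\overline\cO$ and is not affine. For $\lambda\in\R$ and $k\in\C$ put
\[
\Phi=\tfrac12(\lambda P(z)+kz),\qquad\rho=2\re\Phi=\lambda\re P+\re(kz).
\]
The columns of the matrix $\phi=\operatorname{diag}(e^{i\Phi},e^{-i\overline\Phi})\,\mu$ solve \eqref{dirac} in $\cO$ if the matrix $\mu=\mu(z,k)$ satisfies
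\begin{equation}\label{LS}
\mu_{1j}=\delta_{1j}+\cC(e^{-i\rho}q_{12}\mu_{2j}),\qquad
\mu_{2j}=\delta_{2j}+\cCb(e^{i\rho}q_{21}\mu_{1j}),\qquad z\in\C .
\end{equation}

In \cite{bukh} and \cite{ltv} the phase is quadratic, and the potential is read off at its critical point as $\lambda\to\infty$. We use these solutions in a different way. The term $\lambda P$ makes the potential weakly small, simultaneously for all $k$, and the information is then extracted by the Plancherel theorem in $k$. The relevant measure of smallness is
\[
[q]_\lambda=\sup_k\Big|\int e^{-i\rho}q_{12}\,d\sigma\Big|+\sup_k\Big|\int e^{i\rho}q_{21}\,d\sigma\Big| .
\]

\begin{lemma}\label{solv}
For any $K,\eta>0$ there is $\kappa>0$ with the following property. If $\|q\|_{L^p}\le K$ and $[q]_\lambda\le\kappa$, then \eqref{LS} has a unique bounded solution for every $k\in\C$, and
\[
\|\mu-I\|_{L^\infty(\C^2)}+\|\mu-I\|_{L^4(\C^2)}+\sum_{j=1,2}\|\nabla_z\mu_{jj}\|_{L^4_k(L^{4/3}_z)}\le\eta .
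\]
\end{lemma}

\begin{lemma}\label{choice}
Let $P$ be a phase.

{\rm(a)} If $q\in L^1(\cO)$, then $[q]_\lambda\to0$ as $|\lambda|\to\infty$.

{\rm(b)} For any $K,\kappa>0$ there is $L$ such that, whenever $\|q\|_{L^2},\|q'\|_{L^2}\le K$, every interval of length $L$ contains a point $\lambda$ with $[q]_\lambda+[q']_{-\lambda}\le\kappa$.
\end{lemma}

Let $\mu'$ denote the solution of \eqref{LS} with $q,\lambda,k$ replaced by $q',-\lambda,-k$. Insert the first column of $\phi$ and the second column of $\phi'$ into \eqref{ales}. The two products become $e^{i\rho}\mu_{11}\mu'_{22}$ and $e^{-i\rho}\mu_{21}\mu'_{12}$. The next theorem shows that the resulting operator on $F$ is close in norm to a Fourier transform, however large the potentials are. In dimensions three and higher, a statement of this type was used by Alberti and Santacesaria \cite{asa}.

\begin{theorem}\label{planch}
For any $K,\eta>0$ there is $\kappa>0$ such that, if $\|q\|_{L^p},\|q'\|_{L^p}\le K$ and $[q]_\lambda+[q']_{-\lambda}\le\kappa$, then for all $F\in L^2(\cO)$
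\[
\Big\|\int Fe^{i\rho}(\mu_{11}\mu'_{22}-1)\,d\sigma_z\Big\|_{L^2_k}+\Big\|\int Fe^{-i\rho}\mu_{21}\mu'_{12}\,d\sigma_z\Big\|_{L^2_k}\le\eta\|F\|_{L^2} .
\]
\end{theorem}

\subsection{Determination of the visible frequencies}

A phase $P$ tests $F$ near the point $z$ at the frequency $-\lambda\nabla\re P(z)$, and it amplifies the error in the data by the factor $\exp(\lambda\sup_\cO|\im P|)$. The best phases are thus close to conformal maps onto a strip. This is the origin of the constant $\pi/4$.

\begin{lemma}\label{phases}
Let $z_0\in\overline\cO$, $\xi_0\in\R^2$ and $r(z_0)|\xi_0|<4/\pi$. Then there is a phase $P$ with $\nabla\re P(z_0)=-\xi_0$ and $\sup_\cO|\im P|<1$.
\end{lemma}

\begin{lemma}\label{vis}
Let $P$ be a phase with $\beta=\sup_\cO|\im P|<1$, and put $\delta_P=(1-\beta)/(2\sup_\cO|z|)$. For each $\eta>0$ there are $L$ and $C$ with the following property. For any two coefficients as in Theorem \ref{ineq}, with DtN maps $\Lambda_1,\Lambda_2$, and for any $N\ge1$, there is $\lambda\in[N,N+L]$ such that
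\[
\big\|(e^{i\lambda\re P}F)^{\wedge}\big\|_{L^2(|k|<\delta_PN)}\le\eta\|F\|_{L^2}+CN^3e^{(1+\beta)N/2}\|\Lambda_1-\Lambda_2\| .
\]
\end{lemma}

Theorem \ref{ineq} follows from these two lemmas by a microlocal compactness argument.

\subsection{Invisible perturbations}\label{invis}

Fix $z_0\in U$. Let $\psi$ map $\cO$ conformally onto the strip
\[
S=\{\zeta=x+iy:\ |y|<\pi/2\},\qquad\psi(z_0)=0 .
\]
Then $|\psi'(z_0)|=2/r(z_0)$. Fix $g\in C_0^\infty(-1,1)$ with $0\le g\le1$ and $g(0)=1$. For $0<\ell<\pi/4$ and $A,\omega>0$ put
\[
f(\zeta)=Ae^{-x^2/\ell^2}g(y/\ell)\cos\omega x .
\]
For equation \eqref{cond} let $W=f\circ\psi$ and $\gamma_\pm=1\pm W$. For equation \eqref{schr} let $W=|\psi'|^2f\circ\psi$ and $V_\pm=\pm W$. Denote the corresponding DtN maps by $\Lambda_\pm$.

Oscillating perturbations were used by Mandache \cite{man}. Ours oscillate along a hyperbolic geodesic. The two signs cancel all terms of even order in $f$, which would not be exponentially small.

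\begin{lemma}\label{small}
If $A\le\frac12e^{-4/\ell^2}$, then $\|\Lambda_+-\Lambda_-\|\le Ce^{-(\pi/2-2\ell)\omega}$, where $C$ does not depend on $A$ and $\omega$.
\end{lemma}

\begin{lemma}\label{norms}
The extension of $W$ by zero is smooth. For each $s>0$ and each $\ell$, the quotient $\|W\|_{H^s(\C)}/(A\omega^s)$ has a finite positive limit as $\omega\to\infty$. Moreover,
\[
\lim_{\ell\to0}\ \lim_{\omega\to\infty}\ \frac{\omega^s\|W\|_{L^2(U)}}{\|W\|_{H^s(\C)}}=\Big(\frac{r(z_0)}2\Big)^s .
\]
\end{lemma}

\subsection{Determination of the conductivity}

Let $\gamma$ be as in Theorem \ref{rec}, extended by one outside $\cO$. Take $P(z)=z^2$ and fix $\lambda\ge\lambda_0$. For $k\in\C$ and $j=1,2$, find a function $u$, harmonic in $\C\setminus\overline\cO$ and of class $H^1$ on bounded parts of this set, such that
\begin{equation}\label{ext}
\frac{\partial u}{\partial\nu}=\Lambda_\gamma u\ \text{ on }\partial\cO,\qquad
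\big(e^{-i\Phi}\partial u,\ e^{i\overline\Phi}\,\db u\big)\to(\delta_{1j},\delta_{2j})\ \text{ as }z\to\infty .
\end{equation}
Here $\nu$ is the outward normal. We will see that $u$ is unique up to a constant, and that the vector in \eqref{ext} equals $(\mu_{1j},\mu_{2j})$. Hence $\Lambda_\gamma$ gives the scattering data
\begin{equation}\label{data}
\begin{aligned}
h_{12}(k)&=\lim_{z\to\infty}z\mu_{12}=\frac1\pi\int e^{-i\rho}q_{12}\mu_{22}\,d\sigma_z,\\
h_{21}(k)&=\lim_{z\to\infty}\overline z\mu_{21}=\frac1\pi\int e^{i\rho}q_{21}\mu_{11}\,d\sigma_z .
\end{aligned}
\end{equation}

Next, for a fixed $z$, find a matrix $\widetilde\mu$ with $\widetilde\mu-I\in L^4_k$ such that
\begin{equation}\label{dbark}
\partial_{\overline k}\widetilde\mu_{l1}=-\tfrac i2e^{-i\rho}h_{21}\widetilde\mu_{l2},\qquad
\partial_k\widetilde\mu_{l2}=\tfrac i2e^{i\rho}h_{12}\widetilde\mu_{l1},\qquad l=1,2 .
\end{equation}
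This is the $\db$-equation of Beals and Coifman \cite{bc} for the potential multiplied by a quadratic oscillation. We will show that it has at most one solution for every $z$, and that $\widetilde\mu=\phi\operatorname{diag}(e^{-i\Phi},e^{i\overline\Phi})$ is a solution for almost every $z$. This gives $\mu$ inside $\cO$. Finally, for any $k$,
\begin{equation}\label{final}
q_{12}=e^{i\rho}\,\frac{\db\mu_{12}}{\mu_{22}},\qquad\gamma=\exp(-2\,\cCb q_{12}).
\end{equation}

\section{Proofs}\label{proofs}

\subsection{Preliminary results}

We use without comment that $\cC,\cCb:L^{4/3}(\C)\to L^4(\C)$ and $\nabla\cC,\nabla\cCb:L^t(\C)\to L^t(\C)$, $1<t<\infty$, are bounded. The next two lemmas also hold with $\cC$ and $\cCb$ interchanged. For $t=4$ the first one follows from \cite[Corollary 2.2]{nrt}. We prove it by the Hausdorff--Young inequality, in the spirit of \cite{ltv}.

\begin{lemma}\label{HY}
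If $2<t<\infty$ and $F\in L^2(\cO)$, then $\|\cC(e_kF)(z)\|_{L^t_{z,k}(\C^2)}\le C_t\|F\|_{L^2}$.
\end{lemma}

{\bf Proof.} For a fixed $z$, the function of $k$ in question is the Fourier transform of $F(z')/(\pi(z-z'))$. Therefore, with $t'=t/(t-1)$,
\[
\|\cC(e_kF)(z)\|_{L^t_k}^{t'}\le C\int\frac{|F(z')|^{t'}}{|z-z'|^{t'}}\,d\sigma_{z'} .
\]
By the Hardy--Littlewood--Sobolev inequality, convolution with $|z|^{-t'}$ maps $L^{2/t'}(\C)$ to $L^{t/t'}(\C)$. It remains to take the $L^{t/t'}_z$-norm of both sides. \qed

\begin{lemma}\label{weak}
Let $X$ be $L^\infty(\C)$ or $L^4(\C)$. Let $a,b$ vanish outside $\cO$, and let $\|a\|_{L^p},\|b\|_{L^p}\le K$. Then $\|\cC a\|_{L^\infty}$ and the norm of the operator $v\mapsto\cC(a\,\cCb(bv))$ in $X$ tend to zero as $\|\widehat a\|_{L^\infty}\to0$, uniformly in $a$ and $b$.
\end{lemma}

{\bf Proof.} Put $t=p$ if $X=L^\infty$, and $1/t=1/p+1/4$ if $X=L^4$. Since $p>2$, the operators $\cC,\cCb:L^t(\cO)\to X$ are compact. Hence all the functions $\cCb(bv)$ with $\|b\|_{L^p}\le K$ and $\|v\|_X\le1$ lie in one compact subset of $X$.

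Let $\|a_n\|_{L^p}\le K$ and $\|\widehat a_n\|_{L^\infty}\to0$. Then $a_n\to0$ weakly in $L^p$. Thus, for each $v\in X$, we have $a_nv\to0$ weakly in $L^t$, and so $\cC(a_nv)\to0$ in $X$. The operators $v\mapsto\cC(a_nv)$ are uniformly bounded, so this convergence is uniform on compact sets. Both assertions follow. \qed

\medskip
We also need standard facts about semiclassical measures, see \cite{gmmp} and \cite[Chapters 4, 5]{zw}. For $\alpha\in C_0^\infty(\R^2\times\R^2)$, let $\alpha(z,hD)$ be the standard (left) quantization. Its norm in $L^2$ is at most $\sup|\alpha|+o(1)$ as $h\to0$. Let $h_n\to0$, and let $g_n$ be a bounded sequence in $L^2(\cO)$, extended by zero. After passing to a subsequence, there is a finite positive measure $m$ on $\overline\cO\times\R^2$ such that
\[
\|\alpha(z,h_nD)g_n\|_{L^2}^2\to\int|\alpha|^2\,dm\quad\text{for all }\alpha .
\]
It has the following properties.
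\begin{itemize}
\item[(M1)] If $b_n\to b$ in $C(\overline\cO)$ and $\theta$ is real and smooth near $\overline\cO$, then the measure of the sequence $b_ne^{i\theta/h_n}g_n$ is the image of $|b|^2m$ under $(z,\xi)\mapsto(z,\xi+\nabla\theta(z))$.
\item[(M2)] $m\{|\xi|<\delta\}\le(2\pi)^{-2}\liminf\|\widehat g_n\|^2_{L^2(|k|<\delta/h_n)}$.
\item[(M3)] If $h_n^{s_0}\|g_n\|_{H^{s_0}(\C)}$ is bounded for some $s_0>0$, then $|g_n|^2d\sigma$ converges weakly to the projection of $m$ onto $\overline\cO$.
\end{itemize}

\subsection{Proof of Lemma \ref{solv}}

Put $a=e^{-i\rho}q_{12}$ and $b=e^{i\rho}q_{21}$. For every $k$ we have $\|\widehat a\|_{L^\infty}+\|\widehat b\|_{L^\infty}=[q]_\lambda\le\kappa$. System \eqref{LS} is equivalent to
\[
\begin{aligned}
\mu_{21}&=\cCb b+\cCb(b\,\cC(a\mu_{21})),&\qquad\mu_{11}&=1+\cC(a\mu_{21}),\\
\mu_{12}&=\cC a+\cC(a\,\cCb(b\mu_{12})),&\qquad\mu_{22}&=1+\cCb(b\mu_{12}).
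\end{aligned}
\]
Let $\kappa$ be small. By Lemma \ref{weak}, the operators in the equations for $\mu_{21}$ and $\mu_{12}$ have norms at most $1/2$ both in $L^\infty$ and in $L^4$. Hence the bounded solution exists and is unique, and
\[
\|\mu_{21}(\cdot,k)\|_X\le2\|\cCb b\|_X,\qquad X=L^\infty,\ L^4 .
\]
Lemma \ref{weak} also shows that $\|\cCb b\|_{L^\infty(\C^2)}\to0$ as $\kappa\to0$. Lemma \ref{HY}, applied to $e^{i\lambda\re P}q_{21}$, bounds $\|\cCb b\|_{L^3(\C^2)}$ by $CK$. By interpolation, $\|\cCb b\|_{L^4(\C^2)}\to0$. So $\mu_{21}$ is small in $L^\infty(\C^2)\cap L^4(\C^2)$.

For the diagonal entry we have, for each $k$,
\[
\|\mu_{11}-1\|_{L^\infty_z}\le CK\|\mu_{21}\|_{L^\infty_z},\qquad
\|\mu_{11}-1\|_{L^4_z}+\|\nabla\mu_{11}\|_{L^{4/3}_z}\le C\|a\|_{L^2}\|\mu_{21}\|_{L^4_z} .
\]
The second column is treated in the same way. \qed

\subsection{Proof of Lemma \ref{choice}}

(a) We have to show that $\sup_k|\int e^{i\lambda\re P}e_kv\,d\sigma|\to0$ for $v\in L^1(\cO)$. The function $P''$ has finitely many zeros in $\overline\cO$. By density and a partition of unity, we can therefore assume that $v$ is smooth and is supported in a small disk where the second derivative of $\re P$ in some fixed direction does not vanish. The term $\re(kz)$ does not change second derivatives. So van der Corput's lemma on the lines with this direction gives the bound $C|\lambda|^{-1/2}$, uniformly in $k$.

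(b) Take an integer $J$ with $J(\kappa/4)^2>8|\cO|K^2$. By (a) there is $T$ such that
\[
\sup_k\Big|\int_\cO e^{i\lambda\re P}e_k\,d\sigma\Big|\le|\cO|/J,\qquad|\lambda|\ge T .
\]
Put $L=JT$ and choose points $\lambda_1,\dots,\lambda_J$ with spacing $T$ in the given interval. For any $k_1,\dots,k_J$, the Gram matrix of the functions $e^{i\lambda_j\re P}e_{k_j}$ in $L^2(\cO)$ has norm at most $2|\cO|$. Hence
\[
\sum_{j=1}^J\sup_k\Big|\int e^{i\lambda_j\re P}e_kv\,d\sigma\Big|^2\le2|\cO|\,\|v\|_{L^2}^2 .
\]
We add these inequalities for $v=\overline{q_{12}},\ q_{21},\ q'_{12},\ \overline{q'_{21}}$. It follows that, for some $j$, all four suprema are less than $\kappa/4$. \qed

\subsection{Proof of Theorem \ref{planch}}

Apply Lemma \ref{solv} to $q$ and $q'$ with a small $\eta_1\le1$ in place of $\eta$. By H\"older's inequality in $z$ and then in $k$, the second term does not exceed
\[
\|F\|_{L^2}\|\mu_{21}\|_{L^4(\C^2)}\|\mu'_{12}\|_{L^4(\C^2)}\le\eta_1^2\|F\|_{L^2} .
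\]

For the first term put $v=\mu_{11}\mu'_{22}-1$ and $G=e^{i\lambda\re P}F$. Both factors in $v$ are bounded by $2$. Hence $v(\cdot,k)\in L^4(\C)$, $\db v(\cdot,k)\in L^{4/3}(\C)$, and $\|\db v\|_{L^4_k(L^{4/3}_z)}\le4\eta_1$. By Liouville's theorem, $v=\cC\db v$. The Cauchy kernel is antisymmetric, and therefore
\[
\Big|\int e_kG\,v\,d\sigma_z\Big|=\Big|\int\cC(e_kG)\,\db v\,d\sigma_z\Big|\le\|\cC(e_kG)\|_{L^4_z}\|\db v\|_{L^{4/3}_z} .
\]
By H\"older's inequality in $k$ and Lemma \ref{HY}, the $L^2_k$-norm of the right-hand side is at most $C\eta_1\|F\|_{L^2}$. \qed

\subsection{Proof of Lemma \ref{phases}}

Since $\nabla\re P$, viewed as a complex number, equals $\overline{P'}$, we have to prescribe $P'(z_0)$.

Let $z_0\in\cO$. The conformal map $\chi$ onto the unit disk with $\chi(z_0)=0$ is continuous on $\overline\cO$, because $\cO$ is a Jordan domain. For $\alpha\in\C$ with $|\alpha|<1$, the function
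\[
P_0=\frac2\pi\ln\frac{1+\alpha\chi}{1-\alpha\chi}
\]
satisfies $\sup_\cO|\im P_0|<1$. Its derivative $P_0'(z_0)=\frac4\pi\alpha\chi'(z_0)$ takes every value of modulus less than $4/(\pi r(z_0))$. By Mergelyan's theorem, $P_0$ is a uniform limit of polynomials on $\overline\cO$. We take a close polynomial and restore the derivative at $z_0$ by adding a small linear term.

Let $z_0\in\partial\cO$. By the exterior cone condition, there are points $z_*\to z_0$ with $d:=\operatorname{dist}(z_*,\cO)\ge c_0|z_*-z_0|$. If $|\alpha|<1$, then the function $\alpha d/(z-z_*)$ has modulus at most $|\alpha|$ in $\cO$. The modulus of its derivative at $z_0$ is at least $c_0^2|\alpha|/d$. A suitable choice of $z_*$ and $\alpha$ therefore gives any prescribed derivative.

In both cases, if the resulting function is affine, we add a small multiple of $(z-z_0)^2$. \qed

\subsection{Proof of Lemma \ref{vis}}

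The potentials $q,q'$ associated with the two coefficients are bounded in $L^p$ by a constant depending only on $K$ and $\cO$. Choose $\kappa$ so that Theorem \ref{planch} holds with the given $\eta$ and Lemma \ref{solv} holds with $\eta=1$. Then choose $L$ and $\lambda\in[N,N+L]$ by Lemma \ref{choice}(b).

Let $u_1,u_2$ be the solutions that correspond to the first column of $\phi$ and the second column of $\phi'$. In the case of conductivities we give them mean value zero. The entries of $\mu,\mu'$ are bounded, and their gradients are bounded in $L^p$. For $|k|<\delta_PN$ we have
\[
2\sup_\cO|\im\Phi|\le\lambda\beta+|k|\sup_\cO|z|\le\tfrac12(1+\beta)N+L .
\]
Therefore $\|u_1\|_{H^1(\cO)}\|u_2\|_{H^1(\cO)}\le CN^2e^{(1+\beta)N/2}$.

Thus the left-hand side of \eqref{ales} or \eqref{ales2} is at most $CN^2e^{(1+\beta)N/2}\|\Lambda_1-\Lambda_2\|$. By Theorem \ref{planch}, the integral on the right-hand side differs from $(e^{i\lambda\re P}F)^\wedge(k)$ by a function whose $L^2_k$-norm is at most $\eta\|F\|_{L^2}$. It remains to take the $L^2$-norm over the disk $|k|<\delta_PN$. \qed

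\subsection{Proof of Theorem \ref{ineq}}

Suppose that \eqref{interp} fails for a sequence $N_n\to\infty$ and a sequence of pairs of coefficients. Let $f_n$ be the difference of the coefficients, let $\varepsilon_n$ be the norm of the difference of their DtN maps, and put $h_n=1/N_n$. Then $0\ne f_n\in H^s(\cO)$. Choose $t_n>0$ so that $g_n=t_nf_n$ satisfies
\begin{equation}\label{norm}
\|g_n\|_{L^2(\cO)}+h_n^s\|g_n\|_{H^s(\cO)}=1 .
\end{equation}
Passing to a subsequence, we can assume that $h_n^s\|g_n\|_{H^s(\cO)}\to B\in[0,1]$, and that the functions $g_n$, extended by zero, have a semiclassical measure $m$. The failure of \eqref{interp} gives
\begin{equation}\label{fail}
t_n\varepsilon_n\le e^{-N_n},\qquad\liminf\|g_n\|_{L^2(U)}\ge(1+\delta)(\pi r_U/4)^sB .
\end{equation}

{\it Step 1. The measure $m$ is supported in the set $\{r(z)|\xi|\ge4/\pi\}$.} In particular, it gives no mass to $\partial\cO\times\R^2$.

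Let $F_n$ be the function $F$ from \eqref{ales} or \eqref{ales2} for the $n$-th pair. Then $t_nF_n=b_ng_n$, where $b_n=1$ for potentials and $b_n=\gamma_{1,n}^{-1/2}\gamma_{2,n}^{-1/2}$ for conductivities. The functions $b_n$ are uniformly H\"older continuous and uniformly bounded away from zero. So we can assume that $b_n\to b$ in $C(\overline\cO)$, where $b$ has no zeros.

Let $r(z_0)|\xi_0|<4/\pi$, and take $P$ from Lemma \ref{phases}. Fix $\eta>0$ and take $\lambda_n\in[N_n,N_n+L]$ from Lemma \ref{vis}. By \eqref{fail} and since $\beta<1$, the functions $G_n=e^{i\lambda_n\re P}b_ng_n$ satisfy
\[
\|\widehat G_n\|_{L^2(|k|<\delta_P/h_n)}\le\eta\sup|b_n|+CN_n^3e^{-(1-\beta)N_n/2}=\eta\sup|b|+o(1).
\]
Along a further subsequence $\lambda_n-N_n$ converges, so that $e^{i(\lambda_n-N_n)\re P}$ converges uniformly to a function of modulus one. Now (M1) and (M2) give
\[
\int_{\{|\xi+\nabla\re P(z)|<\delta_P\}}|b(z)|^2\,dm\le\eta^2\sup|b|^2 .
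\]
The left-hand side does not depend on $\eta$, and hence it is zero. The domain of integration is a neighborhood of $(z_0,\xi_0)$. This completes Step 1.

{\it Step 2. No mass escapes to infinite frequency.} Let $s_0=\min(s,1/4)$. Since $s_0<1/2$ and $\cO$ is Lipschitz, extension by zero is bounded from $H^{s_0}(\cO)$ to $H^{s_0}(\C)$. Interpolating between the two norms in \eqref{norm}, we get $\|g_n\|_{H^{s_0}(\C)}\le Ch_n^{-s_0}$. Thus (M3) applies, and for every open $U'\subset\cO$
\begin{equation}\label{mass}
\limsup\|g_n\|^2_{L^2(U')}\le m(\overline{U'}\times\R^2).
\end{equation}

{\it Step 3. We have $\int_{\cO\times\R^2}|\xi|^{2s}\,dm\le B^2$.} Let $w_n$ be the extension of $g_n|_\cO$ with the least $H^s(\C)$-norm. Then
\[
\|w_n\|_{L^2}\le h_n^{-s},\qquad\limsup\big\||h_nD|^sw_n\big\|_{L^2}\le B .
\]
Let $\alpha\in C_0^\infty(\cO\times(\R^2\setminus\{0\}))$ with $0\le\alpha\le1$, and put $\alpha_s=|\xi|^s\alpha$. The operator $\alpha_s(z,hD)$ has norm $O(h^\infty)$ on functions that vanish in $\cO$. Therefore, in $L^2$,
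\[
\alpha_s(z,h_nD)g_n=\alpha_s(z,h_nD)w_n+o(1)=\alpha(z,h_nD)|h_nD|^sw_n+o(1).
\]
Hence $\int\alpha^2|\xi|^{2s}dm\le B^2$. We let $\alpha$ increase to one.

{\it Conclusion.} By Step 1, $|\xi|\ge4/(\pi r_{U'})$ almost everywhere on $\overline{U'}\times\R^2$ with respect to $m$, and the boundary carries no mass. Together with \eqref{mass} and Step 3, this gives
\[
\limsup\|g_n\|_{L^2(U')}\le(\pi r_{U'}/4)^sB .
\]
For $U'=\cO$ the left-hand side equals $1-B$, so $B>0$. For $U'=U$ we then obtain a contradiction with \eqref{fail}. \qed

\subsection{Proof of Lemma \ref{small}}

We transplant the problem to the strip $S$, using the conformal invariance of the Dirichlet integral. Let $v_1,v_2\in H^1(\cO)$ be harmonic. We regard them as functions on $S$. It suffices to prove that
\[
|\langle(\Lambda_+-\Lambda_-)v_1,v_2\rangle|\le Ce^{-t\omega}\|v_1\|_{H^1(\cO)}\|v_2\|_{H^1(\cO)},\qquad t=\pi/2-2\ell .
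\]

{\it Conductivities.} Let $\Pi$ be the orthogonal projection of $L^2(S;\C^2)$ onto the gradients of functions from $H^1_0(S)$. It commutes with translations in $x$. The solution $u$ with conductivity $1+f$ and boundary values $v_1$ satisfies $\nabla u=\nabla v_1-\Pi f\nabla u$. Hence
\[
\langle(\Lambda_+-\Lambda_0)v_1,v_2\rangle=\int_Sf\nabla u\cdot\nabla v_2\,d\sigma=\sum_{n\ge1}(-1)^{n-1}\int_S\nabla v_2\cdot(f\Pi)^{n-1}f\nabla v_1\,d\sigma,
\]
where $\Lambda_0$ is the DtN map of the Laplacian. The series for $\Lambda_-$ is obtained by changing the sign of $f$. So $\langle(\Lambda_+-\Lambda_-)v_1,v_2\rangle$ is twice the sum of the terms with odd $n$.

Write $f=\frac12(f_1+f_{-1})$, where $f_{\pm1}=Ae^{-x^2/\ell^2}g(y/\ell)e^{\pm i\omega x}$. The $n$-th term is the arithmetic mean of the $2^n$ integrals
\[
J=\int_S\nabla v_2\cdot f_{j_1}\Pi f_{j_2}\cdots\Pi f_{j_n}\nabla v_1\,d\sigma,\qquad j_1,\dots,j_n=\pm1 .
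\]
Since $n$ is odd, $j=j_1+\dots+j_n\ne0$.

We now shift $x$ into the complex domain. A harmonic function in $S$ has the form $v=H_1(\zeta)+H_2(\overline\zeta)$, where $H_1,H_2$ are holomorphic in $S$. For $|y|<\ell$ and $|\im\tau|<\pi/2-\ell$ put
\[
v^\tau=H_1(\zeta+\tau)+H_2(\overline\zeta+\tau),\qquad
f^\tau_{\pm1}=Ae^{-(x+\tau)^2/\ell^2}g(y/\ell)e^{\pm i\omega x} .
\]
Since $|\nabla v|^2=2|H_1'(\zeta)|^2+2|H_2'(\overline\zeta)|^2$, we have $\|\nabla v^\tau\|_{L^2(|y|<\ell)}\le\|\nabla v\|_{L^2(S)}$. Also,
\[
\|f^\tau_{\pm1}\|_{L^\infty}\le Ae^{4/\ell^2}\le1/2 .
\]
Let $J(\tau)$ be the integral $J$ with $v_1,v_2,f_{\pm1}$ replaced by $v_1^\tau,v_2^\tau,f_{\pm1}^\tau$. Only the values of $v_1^\tau,v_2^\tau$ in $|y|<\ell$ enter, and $J(\tau)$ is holomorphic for $|\im\tau|<\pi/2-\ell$.

For real $\tau$, translation invariance gives $J=e^{ij\omega\tau}J(\tau)$. By analyticity this identity holds for all admissible $\tau$. We take $\tau=it\operatorname{sgn}j$ and obtain
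\[
|J|\le e^{-t\omega}2^{-n}\|\nabla v_1\|_{L^2}\|\nabla v_2\|_{L^2} .
\]
Summation over $n$ gives the required estimate.

{\it Potentials.} In $S$ the equations take the form $\Delta u=\pm fu$. Let $G$ be the inverse of the Dirichlet operator $-\Delta$ in $L^2(S)$. It has norm one and commutes with translations in $x$. In particular, both Dirichlet problems are uniquely solvable. The expansion above holds with $\Pi$ replaced by $G$, and with $\nabla v_1,\nabla v_2$ replaced by $v_1,v_2$.

By the mean value property, $|v(0)|\le C\|v\|_{H^1(\cO)}$, and $|H_1'|+|H_2'|\le C\|v\|_{H^1(\cO)}$ for $|y|\le\pi/2-\ell$. So
\[
|v^{\pm it}|\le C(1+|x|)\|v\|_{H^1(\cO)},\qquad|y|<\ell .
\]
This growth is absorbed by the Gaussian in the first and the last factor $f^\tau_{\pm1}$. The same shift of $x$ now gives $|J|\le Ce^{-t\omega}2^{-n}\|v_1\|_{H^1(\cO)}\|v_2\|_{H^1(\cO)}$. \qed

\subsection{Proof of Lemma \ref{norms}}

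We have $W=A\,a\cos(\omega\re\psi)$, where the amplitude $a$ is $e^{-x^2/\ell^2}g(y/\ell)$ evaluated at $x+iy=\psi(z)$. In the case of potentials it is multiplied by $|\psi'|^2$.

Let $\varphi=\psi^{-1}$. Koebe's distortion theorem and Cauchy's estimates give $|\varphi^{(j)}|\le C_j|\varphi'|$ for $|y|\le\pi/4$. The case $j=2$ implies that $|\varphi'|^{\pm1}\le Ce^{C|x|}$. Consequently, on the support of $a$, the function $1/|\psi'|$ and each derivative of $\psi$ grow at most exponentially in $|x|$.

A point of this support can approach $\partial\cO$ only if $|x|\to\infty$. Because of the Gaussian factor, all the derivatives of $W$ tend to zero at $\partial\cO$. So the extension by zero is smooth.

Split $a=a_1+a_2$ by a smooth cutoff in $x$, so that $a_1\in C_0^\infty(\cO)$ and $a_2$ is supported in $\{|x|\ge R\}$. For $\omega\ge1$ the bounds above give
\[
\|a_2\cos(\omega\re\psi)\|_{H^s(\C)}\le c_s(R)\,\omega^s,\qquad c_s(R)\to0\ \text{ as }R\to\infty .
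\]
This follows by differentiation for integer $s\ge0$ and by interpolation for other $s$. On the support of $a_1$ we have $|\nabla\re\psi|=|\psi'|\ne0$, and hence
\[
\omega^{-s}(1-\Delta)^{s/2}\big(a_1e^{\pm i\omega\re\psi}\big)=|\psi'|^sa_1e^{\pm i\omega\re\psi}+o(1)\quad\text{in }L^2 .
\]
We let $\omega\to\infty$, use the Riemann--Lebesgue lemma, and then let $R\to\infty$. The result is
\[
\frac{\|W\|^2_{H^s(\C)}}{A^2\omega^{2s}}\to\frac12\int_\cO a^2|\psi'|^{2s}d\sigma,\qquad
\frac{\|W\|^2_{L^2(U)}}{A^2}\to\frac12\int_Ua^2\,d\sigma .
\]

Write these integrals in the variable $\zeta/\ell$. By dominated convergence, the ratio of the first to the second tends to $|\psi'(z_0)|^{2s}=(2/r(z_0))^{2s}$ as $\ell\to0$. \qed

\subsection{Proof of Theorem \ref{main}}

Denote the left-hand side of \eqref{law} by $E(\varepsilon)$.

By the Sobolev embedding theorem, there is $p>2$ such that $\mathcal A$ is bounded in $W^{1,p}(\cO)$ in the case of conductivities, and in $L^p(\cO)$ in the case of potentials. Apply Theorem \ref{ineq} with
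\[
N=|\ln\varepsilon|-(s+1)\ln|\ln\varepsilon| .
\]
The $H^s$-norm of the difference of two coefficients is at most $2M$, and $e^N\varepsilon=|\ln\varepsilon|^{-s-1}$. Since $\delta>0$ is arbitrary,
\[
\limsup_{\varepsilon\to0}|\ln\varepsilon|^sE(\varepsilon)\le2M(\pi r_U/4)^s .
\]

For the lower bound, fix $z_0\in U$ and $\ell$. Define $\omega$ by $Ce^{-(\pi/2-2\ell)\omega}=\varepsilon$, where $C$ is the constant from Lemma \ref{small}. Choose $A$ so that $\|W\|_{H^s(\C)}=M$. By Lemma \ref{norms}, $A=O(\omega^{-s})\to0$ as $\varepsilon\to0$. So, for small $\varepsilon$, the real coefficients $\gamma_\pm$ (or $V_\pm$) belong to $\mathcal A$, and $\|\Lambda_+-\Lambda_-\|\le\varepsilon$. Thus $E(\varepsilon)\ge2\|W\|_{L^2(U)}$, and
\[
\liminf_{\varepsilon\to0}|\ln\varepsilon|^sE(\varepsilon)\ge2M\Big(\frac\pi2-2\ell\Big)^s\lim_{\omega\to\infty}\frac{\omega^s\|W\|_{L^2(U)}}{\|W\|_{H^s(\C)}} .
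\]
By Lemma \ref{norms}, the right-hand side tends to $2M(\pi r(z_0)/4)^s$ as $\ell\to0$. It remains to take the supremum over $z_0\in U$. \qed

\subsection{Proof of Theorem \ref{rec}}

By Lemmas \ref{solv} and \ref{choice}(a), for all large $\lambda$ the solution $\mu$ exists for every $k$, and $|\mu_{22}-1|\le1/2$. All the limits as $\lambda\to\infty$ used in this proof are uniform for $q$ in a compact subset of $L^p(\cO)$. This gives the assertion on the choice of $\lambda_0$.

{\it The exterior problem.} Since $\Phi$ is entire, the columns of $\phi$ solve \eqref{dirac} in the whole plane. They come from solutions of the conductivity equation in $\C$, whose restrictions solve \eqref{ext}.

Conversely, let $u$ solve \eqref{ext}. Extend it into $\cO$ by solving the Dirichlet problem for \eqref{cond}. The boundary condition in \eqref{ext} means that the extension is a weak solution in $\C$. Iterating the $L^t$-estimates for the equation $\Delta u=-\nabla\ln\gamma\cdot\nabla u$, we get $u\in W^{2,p}_{\rm loc}$. By Liouville's theorem, the vector $\gamma^{1/2}(e^{-i\Phi}\partial u,e^{i\overline\Phi}\db u)^t$ is a bounded solution of \eqref{LS}. So it is the $j$-th column of $\mu$.

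{\it The equation in $k$.} The matrix $\mu$ is smooth in $k$. Its derivatives in $k$ and $\overline k$ are Cauchy transforms of compactly supported functions, and so they vanish as $z\to\infty$. Let $\phi^{(1)},\phi^{(2)}$ be the columns of $\phi$. The vector
\[
\partial_{\overline k}\phi^{(1)}=\operatorname{diag}(e^{i\Phi},e^{-i\overline\Phi})\,\big(\partial_{\overline k}\mu_{11},\ (\partial_{\overline k}-\tfrac i2\overline z)\mu_{21}\big)^t
\]
solves \eqref{dirac}. By \eqref{data}, its last factor tends to $(0,-\frac i2h_{21})^t$ as $z\to\infty$. The uniqueness in Lemma \ref{solv} gives $\partial_{\overline k}\phi^{(1)}=-\frac i2h_{21}\phi^{(2)}$. In the same way, $\partial_k\phi^{(2)}=\frac i2h_{12}\phi^{(1)}$. These are equations \eqref{dbark} for $\widetilde\mu=\phi\operatorname{diag}(e^{-i\Phi},e^{i\overline\Phi})$. The entries of $\widetilde\mu-I$ and $\mu-I$ have the same moduli. Hence, by Lemma \ref{solv}, $\widetilde\mu-I\in L^4_k$ for almost every $z$.

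{\it Uniqueness for \eqref{dbark}.} We apply Theorem \ref{planch} to \eqref{data}, with one of the two potentials equal to zero and with $F=q_{21}$ or $F=q_{12}$. As $\lambda\to\infty$, we get
\[
h_{21}=\frac1\pi\int e^{i\rho}q_{21}\,d\sigma+o(1),\qquad h_{12}=\frac1\pi\int e^{-i\rho}q_{12}\,d\sigma+o(1)\quad\text{in }L^2_k .
\]
Put $k=-2\lambda w$, so that $\rho=\lambda\re(z-w)^2-\lambda\re w^2$. Convolution with $\frac\lambda\pi e^{\pm i\lambda\re z^2}$ is the Fourier multiplier $\exp(\mp i(\xi_1^2-\xi_2^2)/(4\lambda))$. It is unitary in $L^2$ and tends strongly to the identity. (This connection with the non-elliptic Schr\"odinger group is taken from \cite{afr}.) Consequently, in $L^2_w$ and uniformly in $z$,
\[
\begin{aligned}
a&:=i\lambda e^{-i\rho}h_{21}=ie^{-i\lambda\re(z-w)^2}q_{21}(w)+o(1),\\
b&:=-i\lambda e^{i\rho}h_{12}=-ie^{i\lambda\re(z-w)^2}q_{12}(w)+o(1).
\end{aligned}
\]

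A row $(v_1,v_2)\in L^4$ of the difference of two solutions of \eqref{dbark} satisfies $\partial_{\overline w}v_1=av_2$ and $\partial_wv_2=bv_1$. By Liouville's theorem,
\[
v_2=\cCb(bv_1),\qquad v_1=\cC(a\,\cCb(bv_1)).
\]
The norm of the last operator in $L^4$ tends to zero as $\lambda\to\infty$, uniformly in $z$. Indeed, for the leading terms of $a$ and $b$ this follows from Lemmas \ref{weak} and \ref{choice}(a). The remainders contribute $o(1)$, because $\|\cC(av)\|_{L^4}\le C\|a\|_{L^2}\|v\|_{L^4}$, and similarly for $\cCb$. Thus $v_1=v_2=0$ for $\lambda\ge\lambda_0$.

So \eqref{dbark} determines $\mu$. The first formula in \eqref{final} follows from \eqref{LS}. The second one holds because $\partial\ln\gamma=-2q_{12}$ and $\ln\gamma$ has compact support. \qed

\end{document}
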